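\documentclass[a4paper, 12pt]{article}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{hyperref}

\newtheorem{teo}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{defin}{Definition}
\newtheorem*{oneteo}{The One-Sided Theorem}
\newtheorem*{propteo}{The Properness Theorem}
\newtheorem*{mainlem}{First Sheet Lemma}

\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\area}{\operatorname{Area}}
\newcommand{\per}{\operatorname{Per}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\LL}{\mathcal{L}}

\title{The Calabi--Yau Problem for Embedded Anisotropic Minimal Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
\noindent Critical points of an anisotropic surface energy in $\R^3$ have neither harmonic coordinate functions nor a monotonicity formula. We show that two central theorems of Colding and Minicozzi nevertheless hold for them, for every even integrand of ellipticity ratio less than $8$. First, an embedded anisotropic minimal disk which comes close to a plane without meeting it has bounded curvature. No bound on the area and no stability is assumed. Second, a complete embedded anisotropic minimal surface of finite topology is proper. We do not use the Colding--Minicozzi theory, so the argument also gives a short proof of both theorems for the area.
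\end{abstract}

\section{Introduction}

A basic question about a complete surface in $\R^3$ is whether its intrinsic geometry controls its position in space. Calabi conjectured that a complete minimal surface is unbounded, and that a nonflat one has unbounded projection to every line. For immersed surfaces both statements are false, by the examples of Nadirashvili \cite{N} and of Jorge and Xavier \cite{J.X}. For embedded surfaces Colding and Minicozzi proved:

\begin{teo}[\cite{C.M3}]\label{CY}
A complete embedded minimal surface of finite topology in $\R^3$ is proper.
\end{teo}

The proof rests on their one-sided curvature estimate, the outcome of a series of four papers:

\begin{teo}[\cite{C.M2}]\label{CM}
There is $\varepsilon>0$ with the following property. Let $\Sigma\subset B_{2R}\cap\{z>0\}$ be an embedded minimal disk with $\partial\Sigma\subset\partial B_{2R}$. Then $|A|\leq 1/R$ on every component of $\Sigma\cap B_R$ which meets $B_{\varepsilon R}$.
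\end{teo}

Theorem \ref{CY} has been extended to other classes of minimal surfaces \cite{M.R, M.P.R2}, and the estimates behind it to constant mean curvature \cite{M.T}. These extensions take Theorem \ref{CM} as an input.

Here we change the functional. Let $\Phi:\R^3\setminus\{0\}\to(0,\infty)$ be smooth, even and homogeneous of degree one. For a unit vector $\nu$ let $\Phi''(\nu)$ be the restriction of the Hessian of $\Phi$ to $\nu^\perp$, and assume that
$$\lambda_1 I\leq\Phi''(\nu)\leq\lambda_2 I$$
for constants $0<\lambda_1\leq\lambda_2$. A surface with unit normal $\nu$ is {\it $\Phi$-minimal} if it is critical for $\int\Phi(\nu)$. For $\Phi(\nu)=|\nu|$ these are the minimal surfaces. For other integrands the coordinate functions are not harmonic, and Allard \cite{A} showed that the monotonicity formula essentially characterizes the area, up to a linear change of coordinates.

The known curvature estimates for $\Phi$-minimal surfaces require some information of another kind. It can be a bound on area or total curvature, as in the work of White \cite{W} and in the recent Allard-type theorems \cite{F.T, D.F.T}, or it can be stability, as in \cite{Lin, C.M1, D.H.W}. There are also half-space theorems for graphs and for minimizers \cite{D.M.Y.Z, Y}. None of these results applies to an arbitrary embedded disk, which may be unstable and have as much area as one likes. This leaves the question: do Theorems \ref{CY} and \ref{CM} hold for anisotropic energies? As far as we know this was open even for integrands arbitrarily close to the area.

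Our starting point is a theorem from a different setting. It is due to Collin, Hauswirth and Rosenberg for horizontal slabs of $\mathbb{H}^2\times\R$, and to Lima in general:

\begin{teo}[\cite{C.H.R, L}]\label{slab}
A properly embedded simply connected minimal surface in a generalized slab of $\mathbb{E}(-1,\tau)$ is an entire graph.
\end{teo}

Lima's definition of a generalized slab isolates what the proof needs, namely a family of compact minimal annuli which cross the region. Dragging them produces paths in the surface, and these paths contradict the maximum principle at any point with a vertical tangent plane. This mechanism involves no area, so it makes sense for anisotropic energies. We turn it into a local estimate for the lowest sheet of a disk, and derive the rest from that estimate. We work with the following integrands.

\begin{defin}
The integrand $\Phi$ is pinched if one can take $\lambda_2<8\lambda_1$.
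\end{defin}

\noindent
{\bf Remark 1:} This is the condition under which De Rosa, Halavati and Wang \cite{D.H.W} prove a Bernstein theorem for stable surfaces in $\R^3\setminus\{0\}$. We use it only through that statement (Lemma \ref{bern}), and we do not know whether our theorems hold without it. It does not require $\Phi$ to be close to the area; see section 7.
\\

From now on $\Phi$ is pinched and constants depend only on $\Phi$. {\it Embedded} means injectively immersed. We write $B_r$ for open Euclidean balls and $\B_r$ for open intrinsic balls. Our results are:

\begin{oneteo}
There is $\varepsilon>0$ with the following property. Let $\Sigma$ and $\Sigma'$ be disjoint $\Phi$-minimal surfaces, properly embedded in $B_R(0)$, with $\Sigma$ simply connected. If $\Sigma'$ meets $B_{\varepsilon R}(0)$, then $|A|\leq 1/(\varepsilon R)$ on $\Sigma\cap B_{\varepsilon R}(0)$.
\end{oneteo}

When $\Sigma'$ is a plane, this and the Harnack inequality give Theorem \ref{CM} for $\Phi$-minimal disks.

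\begin{propteo}
A complete connected embedded $\Phi$-minimal surface of finite topology, with compact or empty boundary, is proper. Moreover:
\begin{itemize}
\item[a)] There is $C$ such that, if $\B_R(x)$ is a relatively compact disk in an embedded $\Phi$-minimal surface $\Sigma$ and $|A|(x)\geq 1/s$, then
$$\dist_\Sigma(x,y)\leq C\bigl(|x-y|+s\bigr)\quad\text{for all } y\in\B_{R/C}(x);$$
\item[b)] A nonflat, complete, embedded, simply connected $\Phi$-minimal surface without boundary meets every $\Phi$-minimal surface properly embedded in $\R^3$. In particular it lies in no half-space.
\end{itemize}
\end{propteo}

The broad plan is that of \cite{C.M2, C.M3}: find a multi-valued graph near a point of large curvature, extend it using the sublinear growth of its separation, and follow a chain of such graphs downwards. What replaces most of the analysis in those papers is the First Sheet Lemma of section 3, together with a planarity argument (Proposition \ref{three}) which shows that three nearby sheets of a disk can become singular at only one point.

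Section 2 collects the facts we need about $\Phi$-minimal surfaces and constructs the annuli. Section 3 treats the lowest sheet and section 4 the multi-valued graphs. The two theorems are proved in sections 5 and 6, and section 7 gives examples.

\section{Anisotropic minimal surfaces}

Surfaces have no boundary unless we say so, and points in different components are at infinite intrinsic distance. We write points of $\R^3$ as $(x,z)$ and call $P=\{z=0\}$ the horizontal plane, with disks $D_r\subset P$. Any plane may play this role, with uniform constants.

The equation of a $\Phi$-minimal surface is $\tr(\Phi''(\nu)A)=0$. In a principal frame it reads
\begin{equation}\label{eq}
b_1\kappa_1+b_2\kappa_2=0,\qquad \lambda_1\leq b_1\leq b_2\leq\lambda_2,
\end{equation}
where the $b_i$ are the diagonal entries of $\Phi''(\nu)$. Hence $K\leq0$ and $|A|^2\leq 9|K|$.

\subsection{Graphs and disks}

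The graph of $u$ is $\Phi$-minimal if $\operatorname{div}D\Psi(\nabla u)=0$, where $\Psi(\xi)=\Phi(-\xi,1)$. Since $\Phi$ is even, the orientation plays no role. The difference of two solutions solves a linear elliptic equation, so the strong maximum principle, the Harnack inequality and the Schauder estimates apply to it. Two tangent $\Phi$-minimal surfaces either coincide locally, or cross along $2k\geq4$ arcs issuing from the point of contact, transversally away from that point \cite{H.W}. A compact $\Phi$-minimal surface lies in the convex hull of its boundary.

The {\it curvature scale} $\rho(p)$ is the supremum of the $r$ such that $\B_r(p)$ is relatively compact and $|A|\leq1/r$ on it. It is $1$-Lipschitz for the intrinsic distance. Near $p$ the surface is a graph over a tangent disk of radius $c\rho(p)$, with scale-invariant bounds on all derivatives. The usual point-picking argument gives:

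\begin{lem}\label{small}
For each $\eta>0$ there is $\varepsilon>0$ such that, if $\B_{2r}(p)$ is relatively compact and $\int_{\B_{2r}(p)}|A|^2\leq\varepsilon$, then $|A|\leq\eta/r$ on $\B_r(p)$.
\end{lem}

\begin{proof}
Otherwise, rescaling at a maximum point of $(\frac32r-\dist(p,\cdot))|A|$ gives a ball of radius $\eta/4$ on which $|A|\leq2$, with $|A|=1$ at its center. By the Schauder estimates this ball has a definite total curvature.
\end{proof}

\begin{defin}
A $\Phi$-minimal surface is admissible in a convex open set $\Omega$ if it is properly embedded in $\Omega$ and its components are simply connected.
\end{defin}

Each component is then homeomorphic to a plane and divides $\Omega$ in two. A Jordan curve in it bounds a disk, which lies in the convex hull of the curve. It follows that admissibility passes to smaller convex open sets, and to unions of components.

\subsection{Stable surfaces}

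Since $\tr(\Phi''A^2)=|K|\tr\Phi''$, a two-sided $\Phi$-minimal surface is stable if
$$\int|K|\,(\tr\Phi'')f^2\leq\int\Phi''(\nabla f,\nabla f)$$
for all compactly supported $f$. This is equivalent to the existence of a positive Jacobi field \cite{F.S}. A surface without vertical tangent planes is therefore stable. So is a smooth limit of two disjoint sheets, because their normalized distance converges to a positive Jacobi field.

The next lemma is the Bernstein theorem of \cite{D.H.W}, which extends the Stability Lemma of \cite{M.P.R1}. We include a proof of the form we need.

\begin{lem}\label{bern}
Let $X:M\to\R^3$ be a connected two-sided stable $\Phi$-minimal immersion. Suppose that $X$ tends to $0$ along every divergent path of finite length. Then $M$ is flat.
\end{lem}

\begin{proof}
Remove the discrete set $X^{-1}(0)$. The metric $\hat g=g/|X|^2$ is complete. With $H=\kappa_1+\kappa_2$ and $t=\langle X,\nu\rangle/|X|^2$ we have $\Delta\log|X|=2t^2+Ht\geq-H^2/8$. Put $k=b_2/b_1\geq1$. By \eqref{eq}, $H^2=|K|(k-1)^2/k$. Thus
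$$-\hat K\,d\hat A\leq\Bigl(|K|+\frac{H^2}{8}\Bigr)dA\leq\frac{1+k}{2}|K|\,dA\leq\frac{\tr\Phi''}{2\lambda_1}|K|\,dA.$$
Stability gives $\int(|\hat\nabla f|^2+a\hat Kf^2)\,d\hat A\geq0$ with $a=2\lambda_1/\lambda_2>1/4$. A complete noncompact surface satisfying such an inequality with $a>1/4$ is conformally a finitely punctured closed surface \cite[Theorem 1.1]{B.C}. Logarithmic cutoff functions in the stability inequality now give $K=0$.
\end{proof}

Applied to complete surfaces, the lemma yields by the usual blow-up argument the estimate
\begin{equation}\label{stable}
\rho(p)\geq cr\quad\text{if $\B_r(p)$ is two-sided, stable and relatively compact.}
\end{equation}

As in \cite{H.M}, we can place a stable surface between two disjoint ones.

\begin{lem}\label{sep}
Let $S,S'$ be disjoint connected $\Phi$-minimal surfaces, properly embedded in $B_R$. There is a $\Phi$-minimal surface $\Gamma$, properly embedded in $B_{R/2}$, which meets every path from $S$ to $S'$ in $B_{R/2}$ and has $\rho\geq cR$ in $B_{R/4}$. Each of its components is either contained in $S\cup S'$ or disjoint from it.
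\end{lem}

\begin{proof}
Let $U$ be the side of $S$ which does not contain $S'$, and define $U'$ symmetrically. Let $E$ minimize the $\Phi$-perimeter in $B_{R/2}$ among sets which contain $U$ and miss $U'$.

In a small ball centered on $S$, the set $U$ is minimizing, being calibrated by the translates of $S$. If $F$ is a compact perturbation of $E$ in this ball, then $\per(F\cap U)\geq\per(U)$ there. From $\per(F\cup U)+\per(F\cap U)\leq\per(F)+\per(U)$ we get $\per(F)\geq\per(F\cup U)\geq\per(E)$. The same holds near $S'$. So $E$ is locally minimizing without constraint, and $\Gamma=\partial E$ is smooth by the regularity theorem of \cite{A.S.S}.

The last assertion is the strong maximum principle. Each component of $\Gamma$ can be moved to at least one side, so it is stable and \eqref{stable} applies.
\end{proof}

\subsection{Annuli}

The following thin annuli take the place of catenoids.

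\begin{lem}\label{annuli}
There is $\beta>0$ such that, for each horizontal unit vector $e$, there is a smooth function $F$ on the cone $\{|z|<\beta|x|\}$ with these properties. It is homogeneous of degree one, $0.9|x|\leq F\leq1.1|x|$, its level sets are $\Phi$-minimal, and $e$ is normal to $\{F=1\}$ at some point of $P$.
\end{lem}

\begin{proof}
In cylindrical coordinates, the surface $r=1+v(\theta,z)$ is $\Phi$-minimal if $v$ solves an elliptic equation $a^{ij}(\theta,v,Dv)v_{ij}=b(\theta,v,Dv)$. We solve it on $|z|\leq h$ with $v=0$ for $z=\pm h$. The function $V(\theta',z')=v(h\theta',hz')/h$ must satisfy $a^{ij}(h\theta',hV,DV)V_{ij}=hb$ on a periodic strip of width $2$. By the barrier $1-z'^2$ and the Schauder estimates, the Dirichlet problem for $a^{ij}(h\theta',0,0)\partial_{ij}$ has an inverse bounded independently of $h$. For small $h$ the contraction principle gives a solution with $\|V\|_{C^{2,1/2}}\leq Ch$. Hence $|v|+|Dv|\leq Ch$. Fix such an $h$.

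By the convex hull property $v\leq0$, and by the Hopf lemma $\pm v_z>0$ for $z$ near $\pm h$. If $e$ has angle $\theta_0$, the coordinate in the direction $e$ is $(1+v)\cos(\theta-\theta_0)$. On the rectangle $|\theta-\theta_0|\leq1$, $|z|\leq h$, each of its partial derivatives has opposite signs on the corresponding opposite sides. So it has a critical point, at a height $z_e$ which stays away from $\pm h$ uniformly in $e$. Move $(0,z_e)$ to the origin. The dilates of the annulus then foliate a cone, and they are the level sets of $F$.
\end{proof}

\section{The first sheet}

Let $Z=D_1\times(-1,1)$. The following is our local version of Theorem \ref{slab}.

\begin{mainlem}
There is $\varepsilon_0>0$ with the following property. Let $\Sigma$ be admissible in $Z$, contained in $\{z>-\varepsilon_0\}$, and suppose that it meets $B_{\varepsilon_0}(0)$. Then every vertical line through $D_{1/2}$ meets $\Sigma$, and the lowest points of intersection form a smooth graph with gradient and curvature at most $1$.
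\end{mainlem}

\begin{proof}
Let $\Sigma_n$ satisfy the hypotheses with constants tending to $0$. We prove the conclusion for large $n$. By a {\it cylinder} we mean a set $D\times(-t,t)\subset Z$, with $D$ a disk. The first claim is a one-sided form of the Dragging Lemma of \cite{C.H.R}.
\\\\
\textbf{Claim 1:} Let $S_n$ be a component of $\Sigma_n$ in a cylinder over $D$. If one point of $D$ is a limit of points of $S_n$, then all are.

\begin{proof}
Otherwise a subsequence of $S_n$ converges to a closed set $Y$ which meets $D$ without containing it. Choose $a\in D\setminus Y$ so close to $Y\cap D$ that $\overline{D_{2r}(a)}\subset D$, where $r=\dist(a,Y\cap D)$. Choose $h\in(0,t)$ such that $Y$ misses $\overline{D_{r/2}(a)}\times[0,h]$. For $k$ large and then $\delta$ small, $\varphi=\delta(|x-a|^{-k}-(2r)^{-k})$ is a strict subsolution on $r/2\leq|x-a|\leq2r$, and $\varphi<h$ there.

Consider $z-\varphi$ on the compact part of $S_n$ over this annulus with $z\leq h$. It is at least $-o(1)$ on the boundary, and it takes values below a fixed negative number. So it has an interior minimum, against the maximum principle.
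\end{proof}

Call a point of $\Sigma_n$ {\it exposed} if it is the lowest point of $\Sigma_n$ on its vertical line. By Claim 1 every point of $D_1$ is a limit of exposed points.
\\\\
\textbf{Claim 2:} If exposed points $\zeta_n,\zeta_n'$ converge to the same $a\in D_1$, they are joined in $\Sigma_n$ by paths whose diameters tend to $0$.

\begin{proof}
Suppose that along a subsequence they lie in different components of $\Sigma_n\cap B_\delta(a)$. Let $\Gamma_n$ be given by Lemma \ref{sep}. Take a cylinder $Z'=D_t(a)\times(-t,t)$ with $t\ll\delta$, and let $S_n,S_n'$ be the components of $\Sigma_n\cap Z'$ containing $\zeta_n,\zeta_n'$. As $Z'$ is simply connected, a single component $G_n$ of $\Gamma_n\cap Z'$ separates $\zeta_n$ from $\zeta_n'$, or contains one of them. Then $S_n$ and $S_n'$ lie weakly on opposite sides of $G_n$.

A subsequence of $G_n$ converges smoothly to a surface through $a$. By Claim 1 the disk $D_t(a)$ lies weakly on both sides of this surface, so they coincide. Thus $G_n$ is a graph tending to $0$. Say that $S_n$ is below it. Then the height tends uniformly to $0$ on $S_n$.

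Since $\zeta_n'$ is exposed, $S_n$ misses the vertical line $\ell_n$ through $\zeta_n'$. Since $S_n$ is simply connected, the angle $\theta$ around $\ell_n$ is a real function on $S_n$. The set $S_n\cap\{t/4\leq\dist(\cdot,\ell_n)\leq t/2\}$ is compact, and nonempty by Claim 1. Let $b_n$ maximize $\theta$ on it, and assume $b_n\to b$. Apply Claim 1 to the component through $b_n$ in a small cylinder around $b$. It gives points of the same set with larger $\theta$, a contradiction.
\end{proof}

\noindent
\textbf{Claim 3:} There are continuous maps $f_n:\overline{D_{0.9}}\to\Sigma_n$ which converge uniformly to the inclusion. The image of $f_n$ contains a whole component $C_n$ of the part of $\Sigma_n$ over $D_{0.8}$.

\begin{proof}
Triangulate the disk with a mesh tending slowly to $0$. Send the vertices to nearby exposed points, and the edges to the paths of Claim 2. The boundary of each triangle goes to a loop in a small ball. By admissibility this loop is contractible in $\Sigma_n$ within that ball, and this defines $f_n$.

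The image lies in one component of $\Sigma_n$. Let $\omega(p)$ be the degree of $f_n$ at a point $p$ of this component lying over $D_{0.8}$; it is locally constant. The vertical projection of $f_n$ has degree $1$ at each point of $D_{0.8}$. At a regular value of the projection, this degree is a sum of terms $\pm\omega(p)$. So $\omega\neq0$ on some component $C_n$, which therefore lies in the image.
\end{proof}

In particular the height tends uniformly to $0$ on $C_n$. Next comes the tangency argument of \cite{C.H.R, L}. It goes back to Rad\'o, and a form of it with catenoids is used in the first paper of \cite{C.M2}.
\\\\
\textbf{Claim 4:} For large $n$, $C_n$ has no vertical tangent plane over $D_{0.7}$.

\begin{proof}
Suppose it has one at $q_n$, and put $t=1/100$. By Lemma \ref{annuli} there is a translate $F_n$ of one of the functions $F$, with vertex at the height of $q_n$, such that $\{F_n=t\}$ is tangent to $C_n$ at $q_n$. On $C_n$ this function is defined except very near the vertex. So $\max(F_n,t/10)$ extends continuously to $C_n$, and we call it $F_n$ again. By the maximum principle it is constant near any local extremum at which $F_n>t/10$.

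The annulus has a definite height, so $C_n$ does not coincide with it near $q_n$. Hence there are at least four sectors at $q_n$, on which $F_n-t$ has alternating signs. Take two negative sectors. Each lies in a component of $\{F_n<t\}$, which is relatively compact and so contains a point where $F_n=t/10$. These two points are $f_n(b)$ and $f_n(b')$, with $b,b'$ within $t/5$ of the vertex. The image of the segment $bb'$ joins them in $\{F_n<t\}$.

We obtain a Jordan curve in $\{F_n<t\}\cup\{q_n\}$ which passes through $q_n$ from one sector to the other. It bounds a disk in $C_n$, and this disk meets a positive sector. So $F_n$ has an interior maximum greater than $t$ on the disk, which is impossible.
\end{proof}

By \eqref{stable}, $C_n$ has bounded curvature over $D_{0.6}$. There it is a union of graphs tending smoothly to $0$; let $G_n$ be one of them. For $a\in\overline{D_{1/2}}$, the point of $G_n$ over $a$ is in the image of $f_n$, so a path of small diameter joins it to the image of a vertex. By Claim 2 another such path leads on to the exposed point over $a$. These paths cannot leave $G_n$. So the exposed points over $D_{1/2}$ are those of $G_n$.
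\end{proof}

We apply the lemma in the following way. Let $G$ be a surface with $\rho\geq r$ at a point $m$. In a cylinder of size $cr$ centered at $m$, with axis normal to $G$, the sheet of $G$ through $m$ is a graph of relative height less than $\varepsilon_0$. Suppose that an admissible surface lies on one side of this graph and comes within $\varepsilon_0cr$ of $m$. Then it has a {\it first sheet}: a graph over a disk of radius $cr/2$, with no other point of the surface between it and $G$.

\begin{lem}\label{facing}
There is $c_0>0$ with the following property. Let $\Sigma$ be admissible in $B_R(p)$, and let $p,p'$ lie in different components. Suppose that $|p-p'|\leq c_0R$ and that the open segment $pp'$ misses $\Sigma$. Then $\rho(p)\geq c_0R$.
\end{lem}

\begin{proof}
Let $S$ be the component of $p$. The surface $\Gamma$ of Lemma \ref{sep} meets the closed segment at a point $m$. Let $G$ be its sheet through $m$. If $p\in G$, then $G\subset S$ and we are done. Otherwise the part of $S$ on the same side of $G$ as $p$ has a first sheet. The segment from $m$ to $p$ meets this sheet, and it can do so only at $p$.
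\end{proof}

\section{Spirals}

A {\it multi-valued graph} over a plane $\Pi$, with center $y\in\Pi$, is the graph of a function $u(r,\theta)$ on a domain in the universal cover of $\Pi\setminus\{y\}$. Its {\it separation} is $w(r,\theta)=|u(r,\theta)-u(r,\theta-2\pi)|$. We always require $w>0$. If $|\nabla u|\leq1$, then $\rho\leq Cr$ at radius $r$, since otherwise a full turn would close up.

\begin{defin}
Let $p\in\Sigma$ and $s=\rho(p)$. We call $p$ an $\varepsilon$-spiral point if $\Sigma$ contains a multi-valued graph over $\{\varepsilon s\leq r\leq s/\varepsilon,\ |\theta|\leq1/\varepsilon\}$, in which $p$ lies over $(s,0)$, and
$$|u|/r+|\nabla u|+r|\nabla^2u|\leq\varepsilon.$$
\end{defin}

\subsection{Limits with three sheets}

Let $\Sigma_n$ be admissible in $B_{R_n}(0)$, with $R_n\to\infty$. To treat all smooth limits at once we fix a nonprincipal ultrafilter. In this subsection, limits and the words ``for large $n$'' refer to it.

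Consider the bounded sequences $p_n\in\Sigma_n$ with $\lim\rho(p_n)>0$, and identify two of them if their intrinsic distance tends to $0$. The local graphs make the set of classes into an oriented surface $\LL$, in general with uncountably many components. The map $X(p)=\lim p_n$ is a $\Phi$-minimal immersion. Each compact subset of $\LL$ has embeddings into $\Sigma_n$, for large $n$, which converge smoothly to $X$. Along a divergent path of finite length, $\lim\rho$ is at most the remaining length. We call the limit of $X$ along such a path an {\it endpoint} of the component.

\begin{lem}\label{flat}
Let $\Lambda$ be a flat component of $\LL$ with at most one endpoint. If $(p_n)\in\Lambda$ and $\lim\rho(p_n)<\infty$, then $p_n$ is an $\varepsilon_n$-spiral point with $\lim\varepsilon_n=0$.
\end{lem}

\begin{proof}
The map $X$ is a local isometry from $\Lambda$ to a plane $\Pi$. Since $\lim\rho(p_n)<\infty$, $\Lambda$ is not complete. Let $q$ be its endpoint. Paths in $\Pi\setminus\{q\}$ lift, so $\Lambda\setminus X^{-1}(q)$ is a connected covering of $\Pi\setminus\{q\}$.

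Suppose its degree $k$ is finite. The unit circle around $q$ gives a Jordan curve in $\Sigma_n$ which is a graph over the $k$-fold circle. The function $u(\theta+2\pi)-u(\theta)$ has mean zero, so embeddedness forces $k=1$. The curve bounds a disk in its convex hull, whose total curvature tends to $0$ by Gauss--Bonnet. By Lemma \ref{small}, $\rho$ is bounded below on this disk. Then $\Lambda=\Pi$ is complete, a contradiction.

So $\Lambda$ is the universal cover of $\Pi\setminus\{q\}$. It follows that $\lim\rho(p_n)=|X(p)-q|$, and the lemma is proved.
\end{proof}

\begin{prop}\label{three}
Suppose that three sequences $p_n,p_n',p_n''\in\Sigma_n$ converge to the same point, and that their mutual intrinsic distances are bounded below. If $0<\lim\rho(p_n)<\infty$, then $p_n$ is an $\varepsilon_n$-spiral point with $\lim\varepsilon_n=0$.
\end{prop}

\begin{proof}
If two points of $\LL$ have the same image, then so do small neighborhoods of them, by embeddedness and the maximum principle. Call two such distinct points {\it adjacent} if, for large $n$, no point of $\Sigma_n$ lies between the two corresponding small graphs.

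Suppose that points of $\Sigma_n$ converge to $X(a)$ from one side of the sheet of $a\in\LL$. Then there is a first sheet on that side, and by the Harnack inequality it has the same limit. So all points of $\LL$ near $a$ have an adjacent point on that side, in a neighborhood whose size depends only on $\lim\rho(a_n)$. Hence this property holds on the whole component of $a$.

Let $\Lambda$ be the component of $p=(p_n)$. Consider the components obtained from it by repeatedly passing to adjacent points, and identify adjacent points. The quotient is a connected surface $\Lambda_0$ immersed by $X$, and the quotient map is a covering. By the hypothesis and the previous paragraph, it has at least three sheets. Also $\Lambda$ is stable, since it has an adjacent sheet. In view of Lemmas \ref{bern} and \ref{flat} it remains to prove:
\\\\
\textbf{Claim:} $\Lambda$ has at most one endpoint.
\\

Suppose $q\neq q'$ are endpoints. Then $\Lambda_0$ contains a properly embedded open arc $\gamma$ of finite length, whose image tends to $q$ at one end and to $q'$ at the other. After a perturbation, $X(\gamma)$ avoids $q,q'$ and is not contained in a line. So there is a linear function $f$ with $\max_\gamma f>\max(f(q),f(q'))$. By the maximum principle, $f$ takes larger values on $\Lambda_0$ arbitrarily near a point where this maximum is attained. Join a point with such a value to $\gamma$ by a short arc $\gamma'$ which meets $\gamma$ only at its end.

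Write $\gamma$ as a compact arc $\gamma_0$ and two tails. Take the tails so short that they lie in small disjoint balls $B,B'$ around $q,q'$, on which $f<\min_{\gamma'}f$. Choose $\delta>0$ such that $B_{2\delta}(q)\subset B$, $B_{2\delta}(q')\subset B'$, and these two smaller balls miss $X(\gamma_0)$. Shorten the tails by removing end pieces of length less than $\min(c_0,1)\delta/2$. Now lift the compact tree formed by $\gamma'$ and the shortened $\gamma$ to three consecutive sheets, and then to $\Sigma_n$. We get three disjoint trees.

At their three ends near $q$ we have $\rho<c_0\delta$. Consecutive ends are joined by short segments whose interiors miss $\Sigma_n$. By Lemma \ref{facing} the three ends are joined by paths in $\Sigma_n\cap B_{2\delta}(q)$. The same holds near $q'$. Thus the three lifts of $\gamma_0$ join a connected set in $B$ to a connected set in $B'$, and meet these sets only at their ends.

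Therefore a component of $\Sigma_n$ contains a graph with two vertices and three edges joining them, each edge containing one lift of $\gamma_0$. This component is a plane, so one edge lies in the disk bounded by the other two. The lift of $\gamma'$ attached to that edge misses the other two edges, so it lies in the disk too. But at its free end $f$ is larger than on the boundary of the disk. This contradicts the convex hull property.
\end{proof}

The ultrafilter was arbitrary. So if $\rho(p_n)$ stays between two positive constants, the conclusion holds with $\varepsilon_n\to0$ in the ordinary sense.

\subsection{Existence}

\begin{prop}\label{exist}
For each $\varepsilon>0$ there is $C$ such that, if $\rho(p)<\infty$ and $\Sigma$ is admissible in $B_{C\rho(p)}(p)$, then $\B_{C\rho(p)}(p)$ contains an $\varepsilon$-spiral point.
\end{prop}

\begin{proof}
Suppose $(\Sigma_n,p_n)$ is a counterexample for $C=n$. As long as it is possible, replace $p_n$ by a point within intrinsic distance $\sqrt n\rho(p_n)$ at which $\rho$ is less than half as large. This process stops, and the total displacement is at most $2\sqrt n$ times the original scale. After rescaling and translating we have $p_n=0$ and $\rho(p_n)=1$. On $\B_{\sqrt n}(p_n)$ we have $\rho\geq1/2$, and there is no $\varepsilon$-spiral point.

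The component $M$ of $p=(p_n)$ in $\LL$ is complete. By Gauss--Bonnet $\Sigma_n$ has no geodesic loop, so $M$ is simply connected. We first show that $M$ has finite total curvature.

Let $M_r=\{r\leq\rho\leq2r\}\subset M$, and let $N_r$ be a maximal subset of $M_r$ with mutual distances at least $r/2$. The number of points of $N_r$ with image in a ball of radius $10r$ is bounded independently of the ball and of $r$. Indeed, otherwise we could find three of them whose images are $o(r)$ apart. Lifting them to $\Sigma_n$ and rescaling, Proposition \ref{three} would give an $\varepsilon$-spiral point.

The balls $\B_{r/2}(x)$, $x\in N_r$, cover $M_r$ and have area at most $Cr^2$. The balls $\B_{6r}(x)$ have bounded overlap, and each has a definite total curvature by Lemma \ref{small}. For $R\geq1$ and $1/2\leq r\leq2R$ it follows that
$$\area\bigl(M_r\cap\B_R(p)\bigr)\leq C\min\Bigl\{\frac{R^3}{r},\ r^2\int_{\B_{R+7r}(p)}|K|\Bigr\}.$$
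Put $a(R)=R^{-2}\area\B_R(p)$. Gauss--Bonnet gives $\int_{\B_{2R}(p)}|K|\leq8a(4R)$. Summing the first bound over dyadic $r$, we get $a(R)\leq CR$. Using the first bound for $r\geq\delta R$ and the second for $r<\delta R$, with $\delta\leq 1/7$, we get
$$a(R)\leq C/\delta+C\delta^2a(4R).$$
Choose $\delta$ with $C\delta^2\leq1/8$ and iterate. Then $a$ is bounded, so $\int_M|K|<\infty$.

By Lemma \ref{small}, $\dist(p,\cdot)|A|\to0$ at infinity. Take $x_j\in M$ at distance $r_j\to\infty$ from $p$. Choose $n_j$ so that $\Sigma_{n_j}$ approximates $\B_{jr_j}(p)$ closely, and form the limit of the surfaces $\Sigma_{n_j}/r_j$. The component of $(x_j)$ is flat and its only possible endpoint is $0$. Moreover $\rho(x_j)\leq1+r_j$. Lemma \ref{flat} gives an $\varepsilon$-spiral point, a contradiction.
\end{proof}

\subsection{Extension}

From now on $\alpha=1/10$.

\begin{prop}\label{extend}
For each $\eta>0$ there is $\varepsilon>0$ with the following property. Let $\Sigma$ be admissible in $B_R(p)$, and let $p$ be an $\varepsilon$-spiral point with $s=\rho(p)\leq\varepsilon R$. Then its multi-valued graph extends in $\Sigma$ over $\{s/100\leq r\leq\varepsilon R,\ |\theta|\leq20\pi\}$, and there
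$$|\nabla u|\leq\eta,\qquad r|\nabla\log w|\leq\eta,\qquad r|\nabla^2u|\leq\eta\Bigl(\frac sr\Bigr)^{1-\alpha}+\eta\Bigl(\frac{r}{\varepsilon R}\Bigr)^{1-\alpha}.$$
\end{prop}

\begin{proof}
Consider a sequence of such surfaces with $\varepsilon\to0$; we omit the index. Let $r_1\in[s,\varepsilon R]$ be maximal such that the graph extends over $s/100\leq r<r_1$, $|\theta|\leq20\pi$, with
\begin{equation}\label{boot}
|\nabla u|+r|\nabla^2u|\leq1,\qquad w\leq\sqrt\varepsilon\,r.
\end{equation}

\noindent
{\bf Step 1}: For any choice of scales $t\in[s/100,r_1]$, a subsequence of the functions $u(t\,\cdot)/t$ extends and converges smoothly to a linear function, on compact subsets of the whole universal cover.
\\

If $t/s$ is bounded this is the definition of a spiral point. If $t/s\to\infty$, apply Proposition \ref{three} to three consecutive turns at radius $t/2$. The limit is the universal cover of a punctured plane. It contains the limit of our graph over $0<r<1$, on which no circle around the center closes up. So the puncture is the center, and the step follows.

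The normalized separations then converge to a positive solution of an equation with constant coefficients. After a linear change of variables this is a positive harmonic function on the universal cover of $\mathbb{C}\setminus\{0\}$, hence a constant. Put $E(r)=\max_{|\theta|\leq20\pi}r|\nabla^2u|$. Uniformly on $[s/100,r_1]$ we have shown that
\begin{equation}\label{sub}
E\to0,\qquad r|\nabla\log w|\to0,\qquad\text{and so}\qquad w/r\leq C\varepsilon(s/r)^{1-\alpha}.
\end{equation}

\noindent
{\bf Step 2}: There is $C_0$ such that for each large $L$ there is $C_L$ for which, far along the sequence,
$$E(r)\leq\frac{C_0}{L}\max_{[r/L,Lr]}E+C_L\frac{w(r,0)}{r}\qquad\text{if }\ Ls/100\leq r\leq r_1/L.$$

Suppose this fails at radii $r$ with $C_L\to\infty$. Rescale so that $r=1$, subtract from $u$ its tangent affine function at $(1,0)$, and divide by $\max_{[1/L,L]}E$. The separations of the resulting functions tend to $0$. So a subsequence converges smoothly to a single-valued solution $v$ of an equation with constant coefficients on $1/L<|x|<L$, with $|\nabla^2v|\leq1/|x|$.

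In a suitable linear complex coordinate $\zeta$, the function $\zeta v_{\zeta\zeta}$ is holomorphic and bounded by a constant. Its Laurent series has no constant term, because $v_\zeta$ is single-valued. The Cauchy estimates give $|\nabla^2v|\leq C/L$ on $|x|=1$. This is a contradiction if $C_0=2C$.
\\\\
{\bf Step 3}: Conclusion.
\\

Fix $L$ with $C_0L^{-\alpha}\leq1/2$. Let $g(r)=(s/r)^{1-\alpha}+(r/r_1)^{1-\alpha}$, and let $m$ be the maximum of $E/g$ on $[s/100,r_1]$. If it is attained in the range of Step 2, then $m\leq m/2+CC_L\varepsilon$. Outside that range $g$ is bounded below and $E\to0$. In both cases $m\to0$. Since $\int g\,dr/r\leq C$, integration gives $\sup|\nabla u|\to0$. Together with \eqref{sub}, this makes \eqref{boot} strict at $r_1$. The graph extends beyond $r_1$ by Step 1, so $r_1=\varepsilon R$. All three estimates follow.
\end{proof}

\section{The One-Sided Theorem}

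The next proposition says that a spiral goes on in both directions, at a definite rate. Call a sequence $x_n\in\Sigma_n$ {\it controlled} if $|x_n|+\rho(x_n)$ is bounded.

\begin{prop}\label{axis}
Let $\Sigma_n$ be admissible in $B_{R_n}(0)$ with $R_n\to\infty$, and suppose there is a controlled sequence. Put $t_n=\sqrt{R_n}$. After passing to a subsequence, the horizontal plane $P$ can be chosen so that:
\begin{itemize}
\item[a)] $\Sigma_n/t_n$ contains multi-valued graphs converging to $P\setminus\{0\}$;
\item[b)] If $q_n\in\Sigma_n$, $q_n\to q$ and $\rho(q_n)\to0$, then $\Sigma_n$ contains multi-valued graphs converging to $(q+P)\setminus\{q\}$;
\item[c)] If $x_n$ is controlled and $T>0$, then for large $n$ there are paths in $\Sigma_n$, of bounded length, from $x_n$ to $\{z<-T\}$ and to $\{z>T\}$.
\end{itemize}
\end{prop}

\begin{proof}
Fix a small absolute constant $\eta$, and take $\varepsilon\leq\eta$ from Proposition \ref{extend}. Below, ``spiral point'' means an $\varepsilon$-spiral point $p$ with $|p|+\rho(p)$ below some fixed bound. Statements hold for large $n$, uniformly in such $p$. The constants do not depend on the bound.
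\\\\
{\bf Step 1}: The horizontal plane.
\\

Spiral points exist by Proposition \ref{exist}. Extend their graphs by Proposition \ref{extend} and rescale by $1/t_n$. A subsequence converges to a plane through $0$, which we take as $P$. This gives a). Every other sequence of spiral points gives the same plane, since two different planes would produce a transverse self-intersection.

Let $p$ be a spiral point and $s=\rho(p)$. Its extended graph is therefore also a multi-valued graph $u_p$ over $P$, with slope at most $4\eta$, defined for $s/10\leq r\leq t_n$ and $|\theta|\leq16\pi$. We put $p$ at $\theta=0$ and orient $\theta$ so that the graph rises with each turn. Let $w_p$ be its separation and $w(p)$ the value at $p$. The slope tends to $0$ at $r=t_n$. Integrating the Hessian bound inwards gives $|\nabla u_p|\leq C(s/r)^{1-\alpha}+o(1)$. Hence
\begin{equation}\label{growth}
|u_p-z(p)|\leq Cs^{1-\alpha}r^\alpha+o(1)\,r,\qquad w_p\geq c\,w(p)(s/r)^\alpha.
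\end{equation}
The first inequality and Proposition \ref{exist} give b).
\\\\
{\bf Step 2}: Cores and their successors.
\\

By Proposition \ref{three}, a spiral point at which $w/\rho$ is small is an $\varepsilon'$-spiral point, with $\varepsilon'$ as small as we like. So we can fix $\sigma\in(0,\eta)$ with this property: if $w(p)\leq\sigma\rho(p)$, then all points of the graph of $u_p$ with $s/4\leq r\leq4s$ and $|\theta|\leq10\pi$ are spiral points, and $\rho/r$ and $w_p/w(p)$ lie in $[0.9,1.1]$ there.

Call a spiral point a {\it core} if $w(p)=\sigma\rho(p)$. If $w(p)<\sigma\rho(p)$, moving radially to $r=s/2$ multiplies $\rho$ by at most $0.55$ and $w/\rho$ by at least $3/2$. Repeating this, we reach a core by a path of length at most $2\rho(p)$. By Proposition \ref{exist}, used with a constant much smaller than $\sigma$, every controlled sequence is at bounded intrinsic distance from a core.

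From a core $p$, go three turns down at constant radius. Then move radially, within $2s/3\leq r\leq3s/2$, until $w=\sigma\rho$. We reach a core $p'$, the {\it successor} of $p$, by a path of length at most $25s$. We have $s/2\leq\rho(p')\leq2s$.
\\\\
{\bf Step 3}: Put $\mu=\sigma/10$ and $h=z-\mu\rho$. There is $C_1$ such that the chain of successors of any core $p_0$ reaches, within length $C_1\rho(p_0)$, a core with $h\leq h(p_0)-\mu\rho(p_0)$.
\\

Let $p_k=(x_k,z_k)$ be the chain. Put $s_k=\rho(p_k)$ and $\ell_k=s_0+\dots+s_k$, and normalize so that $s_0=1$ and $z_0=0$. Then $|p_k-p_0|\leq25\ell_k$ and $\ell_k\leq3\ell_{k-1}$. Let $\ell$ be a large constant, and suppose that
\begin{equation}\label{contra}
z_k\geq\mu s_k-2\mu\qquad\text{whenever }\ell_k\leq\ell.
\end{equation}
We consider only these $k$, and points within distance $C\ell$ of $x_0$. There the error term in \eqref{growth} tends to $0$.

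Let $H_k\subset P$ be the closed disk of radius $s_k/10$ around the center of $u_{p_k}$. For $x\notin H_k$, let $u_k(x)$ and $w_k(x)$ be the values of $u_{p_k}$ and $w_{p_k}$ on the branch $-\pi<\theta\leq\pi$. We claim that
\begin{equation}\label{order}
u_k(x)\leq u_j(x)-w_j(x)\qquad\text{for } j<k \text{ and } x\notin H_j\cup H_k.
\end{equation}
Far from all the disks, the graphs of the $u_{p_i}$ are parts of a single multi-valued graph. In it the ray $\theta=0$ of $u_{p_{i+1}}$ lies at an angle $6\pi$ below that of $u_{p_i}$, up to an error less than $1$. Seen from $x$, each of $H_j,H_k$ subtends an angle less than $\pi$, so some ray from $x$ misses both. Along this ray each polar angle changes by less than $\pi$. Far out, the continuation of $u_k$ is therefore at least one full turn below that of $u_j$. Two sheets over the ray are either equal or disjoint, and \eqref{order} follows.

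We use \eqref{order} three times. First suppose $s_k\geq10$. Choose $x\notin H_0$ within distance $1$ of $x_k$. Then $z_k-1\leq u_k(x)\leq u_0(x)\leq C\ell_k^\alpha$ by \eqref{growth}. With \eqref{contra} this gives, for all $k$,
\begin{equation}\label{up}
s_k\leq C\ell_k^\alpha.
\end{equation}
Next suppose $s_k\leq\mu$. Choose $x\notin H_k$ within distance $\mu$ of $x_0$. Then $u_k(x)\leq\mu-0.9\sigma=-8\mu$, while $z_k\geq-2\mu$. By \eqref{growth}, $\mu\leq Cs_k^{1-\alpha}\ell_k^\alpha$. So for all $k$
\begin{equation}\label{down}
s_k\geq c\,\ell_k^{-2\alpha}.
\end{equation}
Finally, choose $x$ outside $H_0,\dots,H_k$ and within distance $C\ell_k$ of $x_0$. By \eqref{growth} and \eqref{down}, $w_j(x)\geq cs_j(s_j/\ell_k)^\alpha\geq cs_j\ell_k^{-2\alpha}$ for $j<k$. Summing, and using \eqref{growth}, \eqref{contra} and \eqref{up},
$$c\,\ell_{k-1}\ell_k^{-2\alpha}\leq\sum_{j<k}w_j(x)\leq u_0(x)-u_k(x)\leq C\ell_k^{2\alpha}.$$
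As $4\alpha<1$, we get $\ell_k\leq C_2$, where $C_2\geq1$ does not depend on $\ell$. Take $\ell=3C_2$. By \eqref{down} some $\ell_k$ lies in $(C_2,3C_2]$, a contradiction. So \eqref{contra} fails, which proves the step.
\\\\
{\bf Step 4}: Proof of c).
\\

Join $x_n$ to a core and apply Step 3 repeatedly. The length travelled is at most $C_1/\mu$ times the decrease of $h$. Let $p$ be a core on the way. If the point one turn below $p$ has $z\geq-T$, then $\sigma\rho(p)\leq z(p)+T$, and so $h(p)\geq-T$.

Thus the path has bounded length as long as it stays in $\{z\geq-T\}$. In particular $|p|+\rho(p)$ stays below a fixed bound on it, so Step 3 applies at every stage once $n$ is large. For fixed $n$, $\rho$ is bounded below on compact sets, so $h$ drops by a definite amount at each stage. Hence the path enters $\{z<-T\}$. The other direction is symmetric.
\end{proof}

We can now prove the first theorem, in terms of the curvature scale.

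\begin{oneteo}
There is $\varepsilon>0$ with the following property. Let $\Sigma$ be admissible in $B_R(0)$, and let $\Sigma'$ be a $\Phi$-minimal surface, properly embedded in $B_R(0)$ and disjoint from $\Sigma$. If $\Sigma'$ meets $B_{\varepsilon R}(0)$, then $\rho\geq\varepsilon R$ on $\Sigma\cap B_{\varepsilon R}(0)$.
\end{oneteo}

\begin{proof}
Otherwise, after rescaling, there are such pairs $\Sigma_n,\Sigma_n'$ with $R_n\to\infty$, where $\Sigma_n'$ meets $B_1(0)$ and some $x_n\in\Sigma_n\cap B_1(0)$ has $\rho(x_n)\leq1$. We may assume that both surfaces are connected. Let $P$ be given by Proposition \ref{axis}.

Lemma \ref{sep} gives a graph $G_n$ over a disk of radius $cR_n$, centered in $B_1(0)$, with $|A|\leq C/R_n$. It is either disjoint from $\Sigma_n$ or contained in it. A subsequence of $G_n/t_n$ converges to a plane through $0$, which is $P$ by a). Since $t_n/R_n\to0$, a subsequence of $G_n$ itself converges to a horizontal plane meeting $\overline{B_1(0)}$.

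By c) there are paths in $\Sigma_n$ of bounded length from $\{z<-2\}$ to $\{z>2\}$. They meet $G_n$, so they are contained in $G_n$. This is absurd.
\end{proof}

\section{The Properness Theorem}

We first compare distances on an admissible surface.

\begin{prop}\label{chord}
There is $C$ with the following property. If $\Sigma$ is admissible in $B_{Cd}(x)$, and $x,y\in\Sigma$ satisfy $\rho(x)\leq d$ and $|x-y|\leq d$, then $\dist_\Sigma(x,y)\leq Cd$.
\end{prop}

\begin{proof}
It suffices to find $C'$ such that, if $\Sigma$ is admissible in $B_{C'd}(x)$, there are $x'\in\B_{C'd}(x)$ and $y'\in\B_{C'd}(y)$ which either coincide or satisfy $\rho(x')\leq d/2$ and $|x'-y'|\leq d/2$. Indeed we can then iterate. The lengths form a geometric series, and the process stops because $\rho$ is bounded below on compact sets.

Suppose there are counterexamples with $d=1$, $x_n=0$ and $C'=n$. Apply Proposition \ref{axis}. By the One-Sided Theorem, any bounded sequence of points of $\Sigma_n$ lies in the component of $x_n$ in a fixed ball $B_L(0)$. Such a sequence is controlled: if $\rho$ tended to infinity along it, the same would happen on that whole component. There are two cases.
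\\\\
{\bf Case 1}: On each ball, $\rho$ is bounded below independently of $n$.
\\

We have $\dist_{\Sigma_n}(x_n,y_n)\to\infty$. So a path from $x_n$ to $y_n$ in $B_L(0)$ contains more and more points at mutual intrinsic distance at least $1$. Along a subsequence three of them converge to the same point. By Proposition \ref{three} we get $\varepsilon_n$-spiral points with $\varepsilon_n\to0$. Near the center of their graphs $\rho\to0$, a contradiction.
\\\\
{\bf Case 2}: Along a subsequence there are points $q_n\to q$ with $\rho(q_n)\to0$.
\\

By b), sheets of $\Sigma_n$ converge to $\Pi\setminus\{q\}$, where $\Pi=q+P$. By c) there are paths $\gamma_n$ through $x_n$, of bounded length, whose ends lie far above and far below $\Pi$. Parametrize them with constant speed and pass to a uniform limit $\gamma$. Let $t$ be the last time with $\gamma(t)\in\Pi$.

Suppose $\rho(\gamma_n(t))\geq c$ along a subsequence. The sheets through these points converge to a surface which meets $\Pi$ and cannot cross it. So this surface lies in $\Pi$, contrary to the choice of $t$. Hence $\rho(\gamma_n(t))\to0$. If $\gamma(t)\neq q$, this contradicts the One-Sided Theorem in a small ball around $\gamma(t)$, with one of the sheets as $\Sigma'$.

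So the points $x_n'=\gamma_n(t)$ converge to $q$, and $\rho(x_n')\to0$. In the same way we find $y_n'\to q$ at bounded intrinsic distance from $y_n$. This contradicts the choice of the sequence.
\end{proof}

Next we remove the assumption of properness, following the scheme of \cite{C.M3}. For an embedded surface let $\Sigma(x,r)$ be the component of $x$ in $\Sigma\cap B_r(x)$, for the intrinsic topology.

\begin{lem}\label{weak}
There is $\delta>0$ such that, if $\B_R(x)$ is a relatively compact disk in an embedded $\Phi$-minimal surface, then $\Sigma(x,\delta R)$ is relatively compact in $\B_R(x)$. In particular it is admissible in $B_{\delta R}(x)$.
\end{lem}

\begin{proof}
Replace $\Sigma$ by $\B_R(x)$. Let $\tau(y)$ be the supremum of the $r$ for which $\Sigma(y,r)$ is relatively compact. Such a component is admissible, by the convex hull property. The function $\tau$ is bounded below on compact sets.

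If the lemma fails, point-picking as in Proposition \ref{exist} gives rescaled surfaces $\Sigma_n$ and points $x_n=0$ such that $\tau(x_n)=1$, the ball $\B_n(x_n)$ is relatively compact, and $\tau\geq1/2$ on it. For nearby points $y,y'$ of this ball, apply Proposition \ref{chord} to the union of their components in $B_{1/4}(y)$. We find $c>0$ such that
\begin{equation}\label{pair}
|y-y'|\leq c\ \text{ and }\ \dist_{\Sigma_n}(y,y')\geq1\quad\Longrightarrow\quad\rho(y),\rho(y')\geq c.
\end{equation}

Since $\Sigma_n(x_n,2)$ is not relatively compact, it contains a path from $x_n$ which leaves $\B_{n/2}(x_n)$. On this path there are $y_n,y_n'\in\B_{n/2}(x_n)$ with $|y_n-y_n'|\to0$ and $\dist_{\Sigma_n}(y_n,y_n')\to\infty$. By \eqref{pair} they lie on disjoint graphs of a definite size, which have the same limit. So \eqref{pair} applies again at all points within a definite distance of $y_n$, and so on.

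Hence a subsequence of $(\Sigma_n,y_n)$ converges to a complete surface which is everywhere a limit of two disjoint sheets. It is stable, so it is a plane by Lemma \ref{bern}. Then $\Sigma_n(x_n,2)$, which contains $y_n$, lies in a compact graph. This is a contradiction.
\end{proof}

\begin{proof}[Proof of the Properness Theorem]
For a), note that $\rho(x)\leq s$ and $\B_{\delta R}(x)\subset\Sigma(x,\delta R)$. Put $d=|x-y|+s$. If $d/R$ is small, apply Proposition \ref{chord} to $\Sigma(x,\delta R)$. Otherwise the inequality is trivial.

For b), intrinsic balls are disks because $K\leq0$. So the surface is proper by a). If it missed another properly embedded $\Phi$-minimal surface, the One-Sided Theorem with $R\to\infty$ would make it flat.

Now let $\Sigma$ have finite topology, and suppose it is not proper. Then some annular end $\mathcal{E}$ contains a divergent sequence $x_j$ which is bounded in $\R^3$. Let $\mathcal{K}$ be a compact collar of $\partial\mathcal{E}$ in $\mathcal{E}$, and put $r=\dist_\Sigma(\cdot,\mathcal{K})$ and $r_j=r(x_j)\to\infty$. Let $\gamma_j:[0,r_j]\to\mathcal{E}$ be a minimizing geodesic from $\mathcal{K}$ to $x_j$.
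\\\\
\textbf{Claim:} For a suitable $\mathcal{K}$ and a subsequence, $r_j|A|\to0$ uniformly on $\gamma_j([r_j/4,r_j])$.

\begin{proof}
If $\mathcal{E}$ has finite total curvature, this follows from Lemma \ref{small}. Otherwise choose $\mathcal{K}$ with $\int_{\mathcal{K}}|K|>\pi+\int_{\partial\mathcal{E}}|k_g|$. By Gauss--Bonnet, a simple geodesic loop in $\mathcal{E}\setminus\mathcal{K}$ can neither bound a disk nor bound an annulus together with $\partial\mathcal{E}$. So $\B_{r(x)}(x)$ is a disk for each $x\in\mathcal{E}\setminus\mathcal{K}$, and Lemma \ref{weak} applies.

For $i$ much larger than $j$, the surfaces $\Sigma(x_j,\delta r_j/2)$ and $\Sigma(x_i,\delta r_i/2)$ are disjoint, because they lie in disjoint intrinsic balls. The One-Sided Theorem gives $\rho(x_j)\geq cr_j$ for large $j$. Hence a subsequence of the sheets through $x_j$ converges to a plane $\Pi$. The surface $\Sigma$ is embedded, so it cannot cross $\Pi$. It is not flat, so its interior is disjoint from $\Pi$.

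Rescale by $1/r_j$. Suppose that the distance from $\gamma_j(tr_j)$ to $\Pi$ tends to $0$ for some $t\in[1/4,1]$, as it does for $t=1$. By Lemma \ref{weak} and the One-Sided Theorem, these points lie on graphs of a definite size. By the maximum principle these graphs converge smoothly to pieces of $\Pi$. So the same holds for all parameters within a definite distance of $t$. Finitely many steps cover $[1/4,1]$.
\end{proof}

By the claim, the total curvature of the space curve $\gamma_j|_{[r_j/4,r_j]}$ tends to $0$. So its ends are at Euclidean distance $(3/4-o(1))r_j$. But $x_j$ and $\gamma_j(0)$ are bounded, so this distance is at most $r_j/4+O(1)$. This contradiction completes the proof.
\end{proof}

\section{Examples}

\subsection{Example 1}

For $a>1$ consider
$$\Phi_a(\nu)=|\nu|+\sqrt{\nu_1^2+\nu_2^2+a^2\nu_3^2}.$$
The second term is the support function of a spheroid, whose radii of curvature lie between $1/a$ and $a^2$. So we can take $\lambda_1=1+1/a$ and $\lambda_2=1+a^2$, and $\Phi_a$ is pinched for $a\leq3$. Since $\Phi_a^2$ is not a quadratic form, no linear change of coordinates reduces it to the area.

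A helicoid with vertical axis is $\Phi_a$-minimal, as it is for every rotationally symmetric integrand \cite{K.P}. Its small dilates are embedded disks in the unit ball with unbounded area and curvature, so the surface $\Sigma'$ is needed in the One-Sided Theorem. Points on consecutive sheets, far from the axis, show that the term $s$ is needed in part a) of the Properness Theorem.

\subsection{Example 2}

For the same integrands, a radial function $u(r)$ has a $\Phi_a$-minimal graph when $r\psi'(u')=1$, where $\psi(\xi)=\Phi_a(\xi,0,1)$. The function $\psi'$ increases from $0$ to $2$ on $[0,\infty)$, and $\psi''(0)>0$. So the graph becomes vertical at $r=1/2$ and grows logarithmically at infinity. Reflection in the plane of its boundary circle completes it to an embedded annulus.

Shrink this annulus by a factor $t\to0$ and raise it by $\sqrt t$. Inside the unit ball it then lies in $\{z>0\}$, while its neck tends to the origin and has unbounded curvature. Thus simple connectivity cannot be dropped from the One-Sided Theorem.

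\end{document}
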